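\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Limits of Homogeneous Ricci Flows\\ and of Lie Brackets}
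\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two problems about limits that arise from the Ricci flow on metric Lie algebras. We show that a homogeneous Ricci flow on $G/H$ that becomes singular in finite time converges to a metric on a quotient $G/K$, with $K$ compact, and has a unique singularity model $K/H\times\R^k$. This proves a conjecture of B\"ohm. We then ask which nilpotent Lie brackets are limits of other brackets. We prove Vergne's conjecture that no complex nilpotent Lie algebra of dimension at least two is rigid. We also show that in every dimension $n\ge 279$ the nilpotent brackets have interior points in the variety of all Lie brackets. This disproves the conjecture of Grunewald and O'Halloran and gives open sets of metric Lie algebras that flow to nilsolitons.
\end{abstract}

\section{Introduction}\label{intro}

On a homogeneous space, Hamilton's Ricci flow (\cite{hamilton82}) is a system of O.D.E.'s, and one may hope to describe the limit of every solution. For a Lie group it is convenient to hold an inner product fixed and let the structure constants move. The flow then takes place on the variety $\mathcal L_n$ of all $n$-dimensional Lie brackets, and the set $\mathcal N_n$ of nilpotent brackets is closed and invariant.

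T. Payne studied the flow on $\mathcal N_n$ in \cite{payne}. There, every rescaled trajectory converges to a single soliton (\cite{lauret11}), and the limiting Lie algebra need not be isomorphic to the initial one. Payne cautions that outside of $\mathcal N_n$ the limiting geometry cannot simply be read off from the structure constants. Two questions arise. Do other homogeneous solutions have a single limit? And which nilpotent brackets are limits of non-isomorphic brackets at all?

The first question splits into two cases. For solutions that exist for all positive time, blow-downs subconverge to expanding solitons (\cite{bohm-lafuente}). We treat the other case, which includes every invariant metric on a compact homogeneous space other than a torus. C. B\"ohm showed that the singularity is then of Type I, so that blow-ups subconverge, up to coverings, to products of a compact Einstein manifold $E$ and a flat factor (\cite{bohm15}). He conjectured that $E$ comes from a compact intermediate subgroup $H\subset K\subset G$, and he proved this for compact spaces with pairwise inequivalent isotropy summands. A class of metrics on noncompact spaces is treated in \cite{araujo}. Uniqueness theorems for blow-ups of general Ricci flows, such as \cite{colding-minicozzi} and \cite{fang-li}, place restrictions on $E$.

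The second question is older than the Ricci flow. A Lie algebra is \emph{rigid} if all nearby Lie brackets are isomorphic to it. The conjecture named for M. Vergne, which goes back to \cite{vergne}, asserts that a complex nilpotent Lie algebra of dimension at least two is never rigid. F. Grunewald and J. O'Halloran made the stronger conjecture that every such algebra is a degeneration of a non-isomorphic Lie algebra (\cite{grunewald-ohalloran}). R. Carles showed that a rigid nilpotent Lie algebra could have only nilpotent derivations (\cite{carles}). The stronger conjecture is known for algebras with a nonzero semisimple derivation and in dimensions up to seven (\cite{herrera-tirao}). See \cite{tirao-vera} and \cite{bts} for further cases of Vergne's conjecture. To our knowledge, both conjectures have remained open.

Here is a summary of the results. Section \ref{preliminaries} contains background. In Theorem \ref{singular} of Section \ref{trajectories}, we prove B\"ohm's conjecture for all homogeneous spaces. We show moreover that the flow and its blow-up both converge, without passing to subsequences.

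In Section \ref{deformations}, we prove Vergne's conjecture; this is Theorem \ref{vergne}. The idea is that the ideals of codimension one form a projective space, and that in a rigid algebra the most degenerate of them could occur only finitely often.

Finally, in Section \ref{examples}, we construct real and complex Lie algebras all of whose small deformations are nilpotent. By Theorem \ref{interior}, the conjecture of Grunewald and O'Halloran is false in every dimension $n\ge279$. It follows that the change of algebra seen in \cite{payne} occurs on an open set of all metric Lie algebras. The last two sections can be read independently of Section \ref{trajectories}.

\section{Preliminaries}\label{preliminaries}

\subsection{Curvatures of homogeneous spaces}

Let $M=G/H$ be connected of dimension $n$, with $H$ compact, and let $o=eH$. Choose an $\Ad(H)$-invariant splitting $\fr g=\fr h\oplus\fr m$. Invariant metrics are $\Ad(H)$-invariant inner products on $\fr m\cong\fr g/\fr h$. Let $\mu$ be the $\fr m$-component of the bracket on $\fr m$, let $B$ be the Killing form of $\fr g$, and define $N$ by $\la N,X\ra=\tr\mu(X,\cdot)$. For an orthonormal basis $\{e_i\}$, by 7.38 and 7.39 of \cite{besse},
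\begin{align}
\ric(X,X)&=-\tfrac12\sum_i|\mu(X,e_i)|^2+\tfrac14\sum_{i,j}\la\mu(e_i,e_j),X\ra^2\notag\\
&\qquad-\tfrac12B(X,X)-\la\mu(N,X),X\ra,\label{ricci}\\
\scal&=-\tfrac14|\mu|^2-\tfrac12\sum_iB(e_i,e_i)-|N|^2.\label{scalar}
\end{align}
The space of invariant metrics is complete for the Riemannian metric $|\dot g|^2=\tr\big((g^{-1}\dot g)^2\big)$. When $G$ is unimodular, $N=0$ and the gradient of $\scal$ is $-\ric$ (\cite{heber}).

\begin{theorem}[Theorem A, \cite{bwz}]\label{PS}
Let $K$ be compact and let $K/H$ be connected with finite fundamental group. Consider a sequence of invariant metrics of volume one whose scalar curvatures lie in a compact subinterval of $(0,\infty)$ and whose traceless Ricci tensors tend to zero in norm. Then a subsequence converges to an invariant metric.
\end{theorem}

\subsection{Singularities of the Ricci flow}

Let $g_t$, $0\le t<T$, be a maximal invariant solution to $\partial_tg=-2\ric$, with $T<\infty$. The next theorem combines the Type I estimate of \cite{bohm15}, the blow-up theorem of \cite{naber} and \cite{emt}, and the classification of homogeneous gradient solitons in \cite{petersen-wylie}.

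\begin{theorem}[see \cite{bohm15}]\label{typeI}
The curvature of $g_t$ is bounded by $C/(T-t)$. For any sequence $t_j\to T$, set $\lambda_j=2(T-t_j)$. The pointed flows $\lambda_j^{-1}g_{T+\lambda_js}$ subconverge smoothly to a flow whose universal cover is $(E,-2s\,g_E)\times\R^{n-q}$, $s<0$, where $q=\dim E\ge2$ and $\ric(g_E)=g_E$.
\end{theorem}

By Hamilton's distance estimate (Section 17 of \cite{hamilton95}), the curvature bound implies that distances decrease at a rate of at most $C'(T-t)^{-1/2}$. Hence
\begin{equation}\label{distance}
d_0(x,y)\le d_t(x,y)+2C'\sqrt T\qquad\text{for all $x$, $y$ and $t$.}
\end{equation}

\subsection{The space of Lie brackets}\label{brackets}

Let $\F$ be $\R$ or $\C$. The Lie brackets on $\F^n$ form an algebraic set $\mathcal L_n$, which we give the usual topology. The orbits of $GL_n(\F)$ are the isomorphism classes, and the orbit of $\nu$ has dimension $n^2-\dim\Der(\nu)$. A bracket is rigid when its orbit is open. It is a \emph{degeneration} of $\nu$ when it lies in the closure of the orbit of $\nu$. The boundary of an orbit consists of orbits of smaller dimension. Over $\C$, orbit closures are Zariski closed.

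If $D$ is a derivation of a Lie algebra $\fr a$, we write $\fr a_D$ for the Lie algebra $\F x\ltimes\fr a$ in which $\ad_x|_{\fr a}=D$. Its bracket depends continuously on $D$. Any Lie algebra having $\fr a$ as an ideal of codimension one is of this form.

\section{Singular trajectories for the Ricci flow}\label{trajectories}

\subsection{The limit at the singular time}

\begin{theorem}\label{singular}
Let $G$ be a connected Lie group with compact subgroup $H$. Let $g_t$, $0\le t<T<\infty$, be a maximal invariant Ricci flow on $M=G/H$. There is a compact subgroup $K\supset H$, with $K/H$ connected of dimension $q\ge2$, such that as $t\to T$:
\begin{enumerate}
\item The tensors $g_t$ converge to the pullback of an invariant Riemannian metric on $G/K$.
\item The restrictions of $\frac1{2(T-t)}g_t$ to $K/H$ converge to an invariant metric $g_E$ with $\ric(g_E)=g_E$.
\item The pointed manifolds $\big(M,\frac1{2(T-t)}g_t,o\big)$ converge smoothly to the Riemannian product $(K/H,g_E)\times\R^{n-q}$.
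\end{enumerate}
\end{theorem}

\begin{remark}
By Part 1 the flow can be restarted on $G/K$. Thus every homogeneous Ricci flow has a canonical continuation through singularities, with at most $n/2$ singular times.
\end{remark}

\begin{example}
Let $G=SL_2(\C)$ and let $H$ be trivial. Then $K$ must be conjugate to $SU(2)$. So any left-invariant solution that becomes singular converges to a hyperbolic metric on $G/K$, and its singularity model is the round cylinder $S^3\times\R^3$.
\end{example}

We prove the theorem in the rest of this section. Let $\tau=-\ln(T-t)$ and $\bar g=\frac1{2(T-t)}g_t$, and let $R$ be the Ricci endomorphism of $\bar g$. A prime denotes $d/d\tau$, so that
\begin{equation}\label{rescaled}
\bar g'=\bar g-\ric.
\end{equation}
Norms refer to $\bar g$ unless stated otherwise, and limits are taken as $\tau\to\infty$.

\subsection{The collapsing subgroup}

\begin{lemma}\label{splitting}
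There is an $\Ad(H)$-invariant subspace $\fr f$ of $\fr g/\fr h$, of dimension $q\ge2$, with the following property. For any fixed complement $\fr p$ and fixed inner product $\sfQ$, uniformly for $X\in\fr f$ and $Y\in\fr p$,
\begin{gather*}
|RX-X|=o(|X|),\qquad |RY|=o(|Y|),\qquad \la X,Y\ra=o(|X||Y|),\\
|X|^2=e^{o(\tau)}\sfQ(X,X),\qquad |Y|^2=e^{\tau+o(\tau)}\sfQ(Y,Y).
\end{gather*}
\end{lemma}

\begin{proof}
On each limit flow in Theorem \ref{typeI}, the rescaled Ricci endomorphism is a projection that does not depend on time. Therefore $|R'|\to0$, and the eigenvalues of $R$ accumulate only at $0$ and $1$. By continuity, a fixed number $q\ge2$ of them tend to $1$. The corresponding spectral projection $P$ satisfies $|R-P|\to0$ and $|P'|\to0$.

For a fixed vector $X\neq0$, let $s=|X-PX|^2/|X|^2$. By Equation \eqref{rescaled},
\begin{equation}\label{logistic}
s'=s(1-s)+o(1),\qquad(\ln|X|^2)'=s+o(1),
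\end{equation}
uniformly in $X$. So for each $0<\epsilon<\frac12$ there is a time $\tau_\epsilon$ after which $s'\ge\epsilon/4$ whenever $\epsilon\le s\le1-\epsilon$.

Let $\fr f$ be a limit in the Grassmannian of the images of $P(\tau_j)$, for some sequence $\tau_j\to\infty$. A vector in the image of $P(\tau_j)$ has $s\le\epsilon$ on $[\tau_\epsilon,\tau_j]$. Hence $s\to0$ uniformly on $\fr f$.

Vectors in $\ker P(\tau_{1/4})$ have $s\ge\frac34$ from time $\tau_{1/4}$ on, so this kernel is a complement to $\fr f$. By \eqref{logistic}, every $X\notin\fr f$ then has $\liminf\tau^{-1}\ln|X|^2\ge\frac34$, and so has $s>\frac12$ at arbitrarily late times. The open subsets $\{s(\tau)>\frac12\}$ of the $\sfQ$-unit sphere of $\fr p$ increase with $\tau\ge\tau_{1/4}$ and cover the sphere. One of them is therefore the whole sphere, and $s\to1$ uniformly on $\fr p$. All the assertions now follow from \eqref{logistic} and $|R-P|\to0$.
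\end{proof}

\begin{lemma}\label{subgroup}
The preimage $\fr k$ of $\fr f$ in $\fr g$ is a subalgebra. The connected subgroup $K_0$ with Lie algebra $\fr k$ has compact closure in $G$.
\end{lemma}

\begin{proof}
We have $\scal(\bar g)\to q$ and $\bar g\ge e^{o(\tau)}\sfQ$. Equation \eqref{scalar} gives
\begin{equation}\label{mu-bound}
|\mu|\le e^{o(\tau)}.
\end{equation}
Thus for fixed $X,X'\in\fr f$ the length of $\mu(X,X')$ is at most $e^{o(\tau)}$, so $\mu(X,X')\in\fr f$. Hence $\fr k$ is a subalgebra.

The image in $M$ of a fixed smooth path in $K_0$ has $g_t$-length at most $e^{-\tau/2+o(\tau)}$. By \eqref{distance}, the orbit $K_0\cdot o$ is bounded for $g_0$. Since $H$ is compact, $K_0$ has compact closure.
\end{proof}

The group $H$ normalizes $K_0$. Let $K=K_0H$, regarded as a Lie group with identity component $K_0$. We do not yet know that $K$ is closed, but its closure is compact. From now on, $\sfQ$ is an $\Ad(K)$-invariant inner product on $\fr g$, and $\fr g=\fr h\oplus\fr f\oplus\fr p$ is $\sfQ$-orthogonal, with $\fr m=\fr f\oplus\fr p$. Let $\rho(X)=\ad_X|_{\fr p}$ for $X\in\fr k$.

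\subsection{O.D.E.'s on the contracted group}

Let $\widehat G=K\ltimes\fr p$, with $\fr p$ abelian. This is the In\"on\"u--Wigner contraction of $G$, and it is unimodular. The inner product $\bar g$ also defines a metric on $\widehat G/H$, and we mark the quantities for that space with hats.

The brackets $\mu$ and $\hat\mu$ differ only on $\fr p\times\fr p$, and the Killing forms agree on $\fr f\times\fr f$. By Lemma \ref{splitting}, both $|\mu-\hat\mu|$ and $|B-\widehat B|$ are at most $e^{-\tau/2+o(\tau)}$. Equations \eqref{ricci} and \eqref{mu-bound} give
\begin{equation}\label{error}
|\ric-\widehat\ric|=O(e^{-\tau/3}).
\end{equation}

Define inner products $u$ on $\fr f$ and $b$ on $\fr p$, and an $H$-equivariant map $\alpha:\fr f\to\fr p$, by
\[ |X+Y|^2=u(X,X)+b(Y+\alpha X,Y+\alpha X).\]
We measure tensors on $\fr f$ and $\fr p$ with $u$ and $b$. By Lemma \ref{splitting}, $|\alpha|\to0$. The vectors $\tilde X=X-\alpha X$ form the orthogonal complement of $\fr p$. Equation \eqref{rescaled} becomes
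\begin{equation}\label{system}
\begin{gathered}
u'(X,X)=u(X,X)-\ric(\tilde X,\tilde X),\qquad b'=b-\ric|_{\fr p},\\
b(\alpha'X,Y)=-\ric(\tilde X,Y).
\end{gathered}
\end{equation}
In particular, $|u'|\to0$ and $|b'-b|\to0$.

Let $\{X_i\}$ be a $u$-orthonormal basis, let $S(X)$ be the $b$-symmetric part of $\rho(X)$, and set
\begin{align*}
\Omega(X,X')&=\rho(X)\alpha X'-\rho(X')\alpha X-\alpha\mu(X,X'),\\
m(Y,Y)&=\tfrac12\sum_i\big(|\rho(X_i)^*Y|^2-|\rho(X_i)Y|^2\big).
\end{align*}
Write $|S|^2=\sum_i|S(X_i)|^2$ and $|\Omega|^2=\sum_{i<j}|\Omega(X_i,X_j)|^2$. The orthogonal projection of $\hat\mu(\tilde X,\tilde X')$ to $\fr p$ is $-\Omega(X,X')$, so Equation \eqref{ricci} yields
\begin{align}
\widehat\ric(Y,Y)&=m(Y,Y)+\tfrac12\sum_{i<j}b(\Omega(X_i,X_j),Y)^2,\label{ric-p}\\
\widehat\ric(\tilde X,\tilde X)&=\ric_u(X,X)-|S(X)|^2-\tfrac12\sum_i|\Omega(X,X_i)|^2.\label{ric-f}
\end{align}
Here $\ric_u$ is the Ricci form of $(K/H,u)$.

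\begin{lemma}\label{almost}
We have $|\Omega|\to0$, $|S|\to0$ and $|\ric_u-u|\to0$. The group $K$ is compact, and $K/H$ has finite fundamental group. If $b^K$ is the average of $b$ over $K$, then $b=(1+o(1))b^K$.
\end{lemma}

\begin{proof}
The restriction of $\widehat\ric$ to $\fr p$ tends to zero in norm. Since $m$ is traceless, the trace of this restriction is $\frac12|\Omega|^2$. Thus $|\Omega|\to0$, and then $|m|\to0$.

Let $\{Y_j\}$ be a $\sfQ$-orthonormal basis of $\fr p$ that diagonalizes $b$, with eigenvalues $b_1\le b_2\le\cdots$. The numbers $r_{jl}=\sum_i\sfQ(\rho(X_i)Y_j,Y_l)^2$ are symmetric in $j$ and $l$. Therefore
\begin{align*}
\sum_j j\,\frac{m(Y_j,Y_j)}{b_j}
&=\frac12\sum_{j>l}(j-l)\,r_{jl}\Big(\frac{b_j}{b_l}-\frac{b_l}{b_j}\Big)\\
&\ge\frac12\sum_{j>l}r_{jl}\Big(\frac{b_j}{b_l}+\frac{b_l}{b_j}-2\Big)=|S|^2.
\end{align*}
So $|S|\to0$, and Equation \eqref{ric-f} gives $|\ric_u-u|\to0$. By Myers' theorem, $K/H$ is compact with finite fundamental group, and its diameter stays bounded. Hence $K$ is compact.

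Lift a unit speed geodesic of $K/H$ to a curve $k(r)$ in $K$ with $k^{-1}\dot k\in\fr f$. The derivative of $\ln|\Ad(k(r))^{-1}Y|$ is at most $|S|$ in absolute value. As $b$ is $H$-invariant, it follows that $\Ad(k)^*b=(1+o(1))b$ uniformly for $k\in K$.
\end{proof}

\begin{lemma}\label{decay}
$|\Omega|^2=O(e^{-\tau/4})$.
\end{lemma}

\begin{proof}
For an $H$-fixed vector $v\in\fr p$, let $\alpha_vX=\alpha X+\rho(X)v$. Replacing $\alpha$ by $\alpha_v$ does not change $\Omega$. The map $D_v(X+Y)=Y-\rho(X)v$ is a derivation of $\hat{\fr g}$ that vanishes on $\fr h$ and commutes with $\Ad(H)$. The automorphisms it generates preserve scalar curvature, so $\tr(\widehat RD_v)=0$. Since $D_v\tilde X=-\alpha_vX$, this says that
\[ \sum_i\widehat\ric(\tilde X_i,\alpha_vX_i)=\tfrac12|\Omega|^2.\]
Together with \eqref{error} and \eqref{system}, this gives, uniformly in $v$,
\begin{equation}\label{alpha}
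(|\alpha_v|^2)'=(1+o(1))|\alpha_v|^2-|\Omega|^2+O(e^{-\tau/3})|\alpha_v|.
\end{equation}
Let $a=\min_v|\alpha_v|^2\le|\alpha|^2$. This is the squared distance to a fixed subspace for a smoothly varying inner product. So $a$ is smooth, and $a'$ is given by \eqref{alpha} at a minimizing $v$.

The map $\alpha$ extends to a $K$-equivariant $\fr p$-valued one-form $\omega$ on $K/H$, and $d\omega$ equals $\Omega$ at $o$. Write $\omega=\omega_0+d\phi$, with $\omega_0$ coclosed and $\phi$ of mean zero. By uniqueness, $\phi$ is equivariant. Hence $\omega_0$ equals $\alpha_v$ at $o$, where $v=-\phi(o)$. Bochner's formula and the inequality $|\nabla\omega_0|^2\ge\frac12|d\omega_0|^2$ give
\[ \int|d\omega_0|^2\ge2\int\ric_u(\omega_0,\omega_0).\]
If we measure values with $b^K$, both integrands are constant. By Lemma \ref{almost}, we get $|\Omega|^2\ge(2-o(1))a$.

Therefore $a'\le-\frac12a+O(e^{-\tau/3})$ for large $\tau$, and $a=O(e^{-\tau/3})$. Finally, the definition of $\Omega$ and Lemma \ref{splitting} give $|\Omega|^2\le e^{o(\tau)}a$.
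\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{singular}]
Let $c=e^{-\tau}b$. On pairs of $\Ad(H)$-invariant inner products on $\fr f$ and $\fr p$, consider the analytic function
\[ W(u,c)=\widehat\scal(u\oplus c)+\ln\det\nolimits_\sfQ u=\scal(u)-|S|^2+\ln\det\nolimits_\sfQ u.\]
Equations \eqref{ric-p} and \eqref{ric-f} involve $\alpha$ only through terms quadratic in $\Omega$. So by \eqref{error}, \eqref{system} and Lemma \ref{decay}, the curve $\gamma=(u,c)$ satisfies
\[ |\gamma'-\nabla W(\gamma)|\le\eta,\qquad\text{where }\eta=Ce^{-\tau/4}\]
for some $C>0$. Hence $W'\ge\frac12|\nabla W|^2-\frac12\eta^2$ along $\gamma$, and $W$ is bounded below. Since $\scal(u)-|S|^2\to q$, the volume of $u$ is bounded away from zero. It is bounded above by Bishop's inequality. Thus $W$ has a finite limit $W_\infty$, and by Theorem \ref{PS}, $u$ stays in a compact set.

Linear automorphisms of $\fr p$ that commute with $K$ act by isometries on the pairs $(u,c)$ and preserve $W$. At each time, one of them takes $c^K$ to $\sfQ$, and by Lemma \ref{almost} it takes $c$ to $(1+o(1))\sfQ$. After this normalization, $\gamma$ has a compact limit set, on which $W=W_\infty$. Apply the \L ojasiewicz inequality (\cite{lojasiewicz}) on a finite cover of this set. We get $\theta\in[\frac12,1)$ such that $|W_\infty-W|^\theta\le C_1|\nabla W|$ along $\gamma$ for large $\tau$.

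Let $\mathcal E=W_\infty-W+2\eta^2$. Then $\mathcal E'\le-\frac12(|\nabla W|^2+\eta^2)$, so $\mathcal E$ decreases to zero. Also $\mathcal E^\theta\le C_2(|\nabla W|+\eta)$. Hence
\[ |\gamma'|\le|\nabla W|+\eta\le-C_3\,(\mathcal E^{1-\theta})'.\]
So $\gamma$ has finite length and converges to a pair $(g_E,c_\infty)$ of inner products. By Lemma \ref{almost}, $\ric(g_E)=g_E$ and $c_\infty$ is $\Ad(K)$-invariant.

Let $\sigma$ be the identity on $\fr f$ and multiplication by $e^{-\tau/2}$ on $\fr p$. As $|\alpha|\to0$, we have $\sigma^*\bar g\to g_E\oplus c_\infty$. This proves Part 2. It also shows that $g_t=2e^{-\tau}\bar g\to0\oplus2c_\infty$, which is Part 1.

For Part 3, map $\fr p\times K/H$ to $M$ by $(Y,kH)\mapsto\exp(e^{-\tau/2}Y)kH$. This is a rescaled local trivialization of $G/H\to G/K$, so it is an embedding on any given compact set for large $\tau$. Its differential, followed by translation back to $o$ and by $\sigma^{-1}$, is
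\[ (\dot Y,k_*X)\mapsto X+\Ad(k)^{-1}\dot Y+O(e^{-\tau/2}),\]
and the error estimate holds with all derivatives on compact sets. Since $c_\infty$ is $K$-invariant, the pulled back metrics converge smoothly to the product of $c_\infty$ and $g_E$.
\end{proof}

\section{Deformations of nilpotent Lie algebras}\label{deformations}

We turn to the second question of the introduction.

\begin{theorem}\label{vergne}
No complex nilpotent Lie algebra of dimension $n\ge2$ is rigid.
\end{theorem}

We need two lemmas. The first is a special case of a theorem of J. Dixmier, and we include its proof.

\begin{lemma}[\cite{dixmier}]\label{outer}
If $\fr a$ is nilpotent and $\dim\fr a\ge2$, then $\Der(\fr a)/\ad(\fr a)$ has dimension at least two.
\end{lemma}

\begin{proof}
Let $\fr b$ be a nonzero subalgebra of $\fr a$, and write $\fr b=\C y\oplus\fr c$ with $\fr c$ an ideal of $\fr b$. The Hochschild--Serre sequence is
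\[ 0\to\operatorname{coker}\big(y|H^0(\fr c,\fr a)\big)\to H^1(\fr b,\fr a)\to\ker\big(y|H^1(\fr c,\fr a)\big)\to0.\]
The element $y$ acts nilpotently, and $H^0(\fr c,\fr a)$ contains the center of $\fr a$. So the left term is nonzero, and $H^1(\fr b,\fr a)\ne0$ for every $\fr b\ne0$. Now take $\fr b=\fr a$. Then $\fr c\ne0$, so the right term is nonzero as well.
\end{proof}

\begin{lemma}\label{finite}
Let $\fr n$ be a complex nilpotent Lie algebra. Among its ideals of codimension one, let $\fr a$ be one for which $\dim\Der(\fr a)$ is largest. If all derivations of $\fr a$ are traceless, then only finitely many ideals of $\fr n$ are isomorphic to $\fr a$.
\end{lemma}

\begin{proof}
The ideals of codimension one are the kernels of the nonzero elements $\xi$ of $A=(\fr n/[\fr n,\fr n])^*$, so they are parametrized by the projective space $P(A)$. Let $\Sigma\subset P(A)$ be the set of those isomorphic to $\fr a$, and let $\mathcal O\subset\mathcal L_{n-1}$ be the orbit of $\fr a$.

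On each standard affine chart of $P(A)$ we may choose a basis of $\ker\xi$ that depends regularly on $\xi$. Its structure constants define a regular map to $\mathcal L_{n-1}$, and $\Sigma$ is the preimage of $\mathcal O$. Brackets in $\overline{\mathcal O}\setminus\mathcal O$ have larger derivation algebras than $\fr a$, so the map misses them. Thus $\Sigma$ is also the preimage of $\overline{\mathcal O}$, and $\Sigma$ is a projective variety.

The algebraic group $\Aut(\fr a)$ has finitely many components, and $\det=1$ on its identity component. So $\det^k=1$ on $\Aut(\fr a)$ for some $k\ge1$. Fix a basis $e_1,\dots,e_{n-1}$ of $\fr a$ and a volume form $\operatorname{vol}$ on $\fr n$. For $[\xi]\in\Sigma$, choose $x$ with $\xi(x)=1$ and an isomorphism $\phi:\fr a\to\ker\xi$, and set
\[ f(\xi)=\operatorname{vol}(x,\phi e_1,\dots,\phi e_{n-1})^k.\]
This does not depend on the choices. It is nowhere zero and homogeneous of degree $-k$. It is regular, as one sees in the charts above, because $\det^k$ descends to a regular function on $\mathcal O\cong GL_{n-1}(\C)/\Aut(\fr a)$.

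For each linear form $\ell$ on $A$, the product $\ell^kf$ is a regular function on $\Sigma$. It is therefore constant on each irreducible component. So every hyperplane that meets a component contains it, and the components are points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vergne}]
Suppose that $\fr n$ is rigid, and choose an ideal $\fr a$ of codimension one with $\dim\Der(\fr a)$ largest. The set
\[ \mathcal D=\{D\in\Der(\fr a):\fr a_D\cong\fr n\}\]
is nonempty and open, and its elements are nilpotent. Hence all derivations of $\fr a$ are nilpotent. In particular $\dim\fr a\ge2$, Lemma \ref{finite} applies, and by Engel's theorem $\fr o=\Der(\fr a)/\ad(\fr a)$ is a nilpotent Lie algebra.

For each $D\in\mathcal D$, choose an isomorphism $\fr a_D\to\fr n$. It takes $\fr a$ to one of finitely many ideals. If $D$ and $D'$ give the same ideal, then there is an isomorphism $\fr a_D\to\fr a_{D'}$ that preserves $\fr a$. This means that
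\[ \phi D\phi^{-1}=\lambda D'+\ad_y\]
for some $\phi\in\Aut(\fr a)$, $\lambda\ne0$ and $y\in\fr a$.

The identity component of $\Aut(\fr a)$ acts trivially on $\fr o/[\fr o,\fr o]$. So the image of $\mathcal D$ in $\fr o/[\fr o,\fr o]$ lies in a finite union of lines. The image is open, so $\dim\fr o/[\fr o,\fr o]\le1$. As $\fr o$ is nilpotent, it is then generated by one element, and $\dim\fr o\le1$. This contradicts Lemma \ref{outer}.
\end{proof}

\begin{remark}
The ideals in Lemma \ref{finite} need not be defined over $\R$. For a real nilpotent Lie algebra, the theorem gives nontrivial deformations only of its complexification.
\end{remark}

\section{Examples}\label{examples}

\subsection{Lie algebras with only nilpotent deformations}

Theorem \ref{vergne} allows the approximating brackets to lie in varying isomorphism classes. The next theorem shows that this is unavoidable.

\begin{theorem}\label{interior}
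Let $\F$ be $\R$ or $\C$, and let $n\ge279$.
\begin{enumerate}
\item There is a nonempty open subset of $\mathcal L_n$ consisting of three-step nilpotent brackets. In particular, over $\C$, some irreducible component of $\mathcal L_n$ lies in $\mathcal N_n$.
\item There is an $n$-dimensional nilpotent Lie algebra that is not a degeneration of any non-isomorphic Lie algebra.
\end{enumerate}
\end{theorem}

We describe the algebras before giving the proof. They are modifications of central quotients of the Lie algebras associated to graphs in \cite{dani-mainkar}.

\begin{example}\label{graph}
Take the complete graph on vertices $u_1,u_2,v_1,v_2,v_3$, and subdivide the edge $u_1u_2$ by a new vertex $w$. The result has six vertices and eleven edges. Take $k$ disjoint copies, and mark the vertices of the $i$th copy with a superscript $i$. Let $X=\bigoplus X_i$ be the vector space with the vertices as basis. Write $X=U\oplus V\oplus W$ according to their names, and let $U_i=U\cap X_i$.

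Label each edge $pq$ by a vector $z_{pq}=-z_{qp}$ in $Z=\F^m$. Let $Z_i$ be the span of the labels in the $i$th copy. Define skew-symmetric maps $\beta:X\times X\to Z$ and $\psi:X\times X\to W$ by
\[ \beta(p,q)=z_{pq}\ \text{ for edges $pq$},\qquad\psi(u_1^i,u_2^i)=w^i,\]
and by zero on all other pairs of vertices. On $\fr n=X\oplus Z$, let $\nu$ be the bracket that equals $\beta+\psi$ on $X$ and has $Z$ central. The Jacobi identity holds because the only neighbors of $w^i$ are $u_1^i$ and $u_2^i$. We require the labels to satisfy two conditions.
\begin{enumerate}
\item[(A)] The $33$ labels of any three copies are linearly independent.
\item[(B)] For each $i$, the spaces $Z_j$ with $j\ne i$ span $Z$. Any endomorphism of $Z$ that maps $Z_j$ into $Z_j+Z_i$ for all $j\ne i$ lies in $\F\Id\oplus\Hom(Z,Z_i)$.
\end{enumerate}
Then $\fr n$ is three-step nilpotent of dimension $6k+m$.
\end{example}

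\begin{lemma}\label{labels}
If $m\ge33$ and $k\ge m+3$, there are rational labels satisfying (A) and (B).
\end{lemma}

\begin{proof}
Work over $\C$. Condition (A) and the spanning condition are nonempty Zariski open conditions. Fix $i$. On the set where $\dim(Z_i+Z_j)=22$ for all $j\ne i$, the rest of (B) is open by semicontinuity. Rational points are Zariski dense, so it suffices to satisfy this last condition for each $i$ separately.

Let $s_1,\dots,s_m$ be a basis of $Z$, and define $\Theta$ by $\Theta s_a=as_a$. Set $s_{m+1}=s_1+\dots+s_m$ and $s_{m+2}=\Theta s_{m+1}$. Choose $m+2$ copies other than the $i$th. Label the $a$th of them by $s_a$, $s_{a+1}$ and nine generic vectors, with indices modulo $m+2$, and call the span $S_a$. Let all other labels be generic. The sum
\begin{equation}\label{direct}
Z_i+\Theta Z_i+\C s_{m+2}
\end{equation}
is direct for generic $Z_i$, because it is direct when $Z_i$ is spanned by $\Theta^{2l}s_{m+1}$ for $l=1,\dots,11$.

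Since $\dim(S_{a-1}+S_a+Z_i)=32$, we have $(S_{a-1}+Z_i)\cap(S_a+Z_i)=\C s_a+Z_i$. So an endomorphism $B$ as in (B) satisfies $Bs_a\equiv\lambda_as_a$ modulo $Z_i$ for all $a$. After subtracting a scalar, assume that $\lambda_{m+1}=0$. Then $y=\sum_{a\le m}\lambda_as_a$ lies in $Z_i$, and $\Theta y\equiv\lambda_{m+2}s_{m+2}$. As \eqref{direct} is direct, $y=0$. Thus $BZ\subset Z_i$.
\end{proof}

\subsection{The linearized Jacobi identity}

Give $U$, $V$, $W$ and $Z$ the weights $2$, $3$, $4$ and $6$. Let $C^r=\Hom(\Lambda^r\fr n,\fr n)$. Write $C^r=C^r_+\oplus C^r_-$, where $C^r_+$ consists of the components whose output weight is at least the sum of the input weights. Let $\pi$ be the projection to $C^r_-$. Then
\begin{align*}
C^2_+&=\Hom(\Lambda^2U,W)\oplus\Hom\big(\Lambda^2(U\oplus V)\oplus(U\otimes W),\,Z\big),\\
C^3_+&=\Hom(\Lambda^3U,Z).
\end{align*}
The bracket $\nu=[\cdot,\cdot]$ lies in $C^2_+$, and every Lie bracket in $C^2_+$ is nilpotent of step at most three.

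The linearization of the Jacobi identity at $\nu$ is the operator
\[ L\delta(p,q,r)=\sum_{\text{cyc}}\big([\delta(p,q),r]+\delta([p,q],r)\big).\]
It vanishes on the tangent space $\partial C^1$ to the orbit of $\nu$, where
\[ \partial h(p,q)=[hp,q]+[p,hq]-h[p,q].\]

\begin{prop}\label{linear}
If $\delta\in C^2$ and $\pi L\delta=0$, then $\delta\in C^2_++\partial C^1$.
\end{prop}

\begin{proof}
The hypothesis is that $L\delta$ vanishes, except perhaps for its $Z$-component on $\Lambda^3U$. We are free to add elements of $\partial C^1$ to $\delta$. By (A), we may compare coefficients of labels in any equation that involves at most three copies. We will often use that on a connected graph containing a triangle, a function $t$ with $t(p)+t(q)=\lambda$ on every edge is the constant $\lambda/2$.

Let $a$ and $e$ be the $X$- and $Z$-components of $\delta$ on $X\times X$. For vertices $p,q,l$, let $a_{pq}^l$ be the coefficient of $l$ in $a(p,q)$. For $x\in X$, let $t_x(p)$ be the coefficient of $p$ in $a(x,p)$, and let $B_xz$ be the $Z$-component of $\delta(x,z)$. For vertices $p,q,r$ not all in $U$, the $Z$-component of $L\delta$ gives
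\begin{equation}\label{Zeq}
\sum_{\text{cyc}}\big(\beta(a(p,q),r)-B_r\beta(p,q)+e(\psi(p,q),r)\big)=0.
\end{equation}
For $x\in X_i$ and $j\ne i$, the $X$-component of $L\delta(u_1^j,u_2^j,x)$ gives
\begin{equation}\label{Xeq}
a(x,w^j)=\psi(a(x,u_1^j),u_2^j)+\psi(u_1^j,a(x,u_2^j))+\psi(a(u_1^j,u_2^j),x).
\end{equation}

\emph{Step 1: we may assume that all $B_x$ vanish.}
Let $x\in X_i$, and let $pq$ be an edge in a copy $j\ne i$. Equation \eqref{Zeq} reads
\begin{equation}\label{Beq}
B_xz_{pq}=\beta(a(p,q),x)+\beta(a(x,p),q)+\beta(p,a(x,q)).
\end{equation}
The first term on the right is in $Z_i$ and the others are in $Z_j$. By (B), $B_x=\xi(x)\Id+B'_x$ with $B'_xZ\subset Z_i$. Taking $Z_i$-components gives $B'_xz_{pq}=\beta(a(p,q),x)$.

These labels $z_{pq}$ span $Z$, and the map $y\mapsto\beta(y,\cdot)$ is injective on $X_i$. So there is a linear map $h_i:Z\to X_i$ with $B'_xz=\beta(h_iz,x)$ for all $x\in X_i$. Let $h$ be $\sum h_i$ on $Z$ and zero on $X$. After adding $\partial h$ to $\delta$, we have $B_x=\xi(x)\Id$.

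Now the coefficient of $z_{pq}$ in \eqref{Beq} gives $t_x(p)+t_x(q)=\xi(x)$. Hence $t_x=\xi(x)/2$ on the $j$th copy. But the coefficient of $w^j$ in \eqref{Xeq} gives $t_x(w^j)=t_x(u_1^j)+t_x(u_2^j)$. Therefore $\xi(x)=0$.

\emph{Step 2: $\delta(z,\cdot)=0$ for $z\in Z$.}
Fix $z\ne0$. Let $C$ be the $X$-component of $\delta(z,\cdot)$ on $X$, and let $E$ be its $Z$-component on $Z$. The $Z$-component of $L\delta(p,q,z)$ gives
\[ E\beta(p,q)=\beta(Cp,q)+\beta(p,Cq).\]
So $E$ preserves every $Z_j$, and is scalar by (A) and (B). Since $Ez=0$, we get $E=0$.

Given vertices $l\ne p$, choose a neighbor $q\ne p$ of $l$. The coefficient of $z_{lq}$ shows that $l$ does not occur in $Cp$. Thus $C$ is diagonal. Its entries add to zero on each edge, so $C=0$. Finally, $L\delta(z,z',p)=0$ says that $\delta(z,z')$ is central, so its $X$-component vanishes too.

\emph{Step 3: a normalization.}
Let $h$ vanish on $U\oplus Z$, with $hw^i=a(u_1^i,u_2^i)$ and $hV\subset U$. Since $\psi$ is nondegenerate on each $U_i$, we can choose $h|_V$ so that, after adding $\partial h$ to $\delta$,
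\begin{equation}\label{gauge}
a(u_1^i,u_2^i)=0,\qquad a_{uv}^{w^i}=0\quad\text{for vertices }u\in U_i,\ v\in V.
\end{equation}
This does not disturb Steps 1 and 2.

Call a set of three vertices \emph{admissible} if it equals some $\{u_1^i,u_2^i,w^i\}$, or if it does not lie in $U$ and contains no pair $\{u_1^i,u_2^i\}$. For an admissible set $\{p,q,r\}$, Equation \eqref{Zeq} reduces to $\sum_{\text{cyc}}\beta(a(p,q),r)=0$. Comparing coefficients gives two rules.
\begin{enumerate}
\item[(i)] If $pr$ is an edge, then $t_q(p)+t_q(r)=0$.
\item[(ii)] If $l\notin\{p,q\}$ is a neighbor of $r$, then $a_{pq}^l=0$.
\end{enumerate}

\emph{Step 4: $t_q=0$ for every vertex $q$.}
On a copy that does not contain $q$, rule (i) applies to every edge. If $q\notin U$, rule (i) applies to every edge left in its own copy after deleting $q$, and that graph is connected and contains a triangle. Suppose that $q=u_1^i$. Then rule (i) applies to the triangle $v_1^iv_2^iv_3^i$ and to the edge $u_2^iw^i$, and $t_q(u_2^i)=0$ by \eqref{gauge}. The case $q=u_2^i$ is the same.

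\emph{Step 5: $a\in\Hom(\Lambda^2U,W)$.}
By Step 4 and \eqref{gauge}, it remains to consider $a_{pq}^l$ when $l\notin\{p,q\}$ and $\{p,q\}$ is not a pair $\{u_1^i,u_2^i\}$.

If $l\in U$, then $l$ has four neighbors outside $U$. Rule (ii) applies with any of them that differs from $p$ and $q$. If $l\in V$, then $l$ has two neighbors in $V$. Rule (ii) applies with one of them unless they are $p$ and $q$, and in that case it applies with a neighbor in $U$.

Let $l=w^i$. There is nothing to prove if $p,q\in U$, so suppose that $q\notin U$. If $p\notin U_i$, rule (ii) applies with $r=u_1^i$. If $p\in U_i$ and $q\in V$, the coefficient vanishes by \eqref{gauge}. If $p\in U_i$ and $q=w^j$, then $j\ne i$, and \eqref{Xeq} and \eqref{gauge} show that $a(p,w^j)$ is a multiple of $w^j$. This completes Step 5.

Equation \eqref{Zeq} for $(u_1^i,u_2^i,r)$ now gives $e(w^i,r)=0$ for all $r\in V\oplus W$. Hence $\delta\in C^2_+$.
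\end{proof}

We pass from the linear statement to nearby brackets by the implicit function argument of A. Nijenhuis and R. Richardson (\cite{nijenhuis-richardson}).

\begin{proof}[Proof of Theorem \ref{interior}]
Write $n=6k+m$ with $33\le m\le38$. Then $k\ge41\ge m+3$, so Lemma \ref{labels} provides a bracket $\nu$ as in Example \ref{graph}. Let $N$ be a complement to $\pi(\partial C^1)$ in $C^2_-$. By Proposition \ref{linear}, $\pi L$ is injective on $N$.

The orbit of $\nu$ is transverse to $C^2_+\oplus N$ at $\nu$. So every Lie bracket near $\nu$ is isomorphic to one of the form $\nu_++\delta$, with $\nu_+\in C^2_+$ near $\nu$ and $\delta\in N$ near zero. Let $J:C^2\to C^3$ be the quadratic map whose zeros are the Lie brackets, so that $dJ_\nu=L$. Since $J(\nu_+)\in C^3_+$,
\[ 0=\pi J(\nu_++\delta)=\pi\,dJ_{\nu_++\delta/2}(\delta).\]
The operator on the right is close to $\pi L$, so it is injective on $N$. Thus $\delta=0$, and the bracket is nilpotent of step at most three. Having step at least three is an open condition. Over $\C$, a nonempty open subset of an irreducible component is Zariski dense in it, and $\mathcal N_n$ is Zariski closed. This proves Part 1.

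Let $\mathcal U$ be the interior of $\mathcal N_n$ in $\mathcal L_n$. It is nonempty and $GL_n(\F)$-invariant. Choose $\nu_1\in\mathcal U$ whose orbit has the largest dimension. If $\nu_1$ is a degeneration of $\nu_2$, then the orbit of $\nu_2$ meets $\mathcal U$, so its dimension is at most that of the orbit of $\nu_1$. Hence $\nu_1$ is not in the boundary of the orbit of $\nu_2$, and the two are isomorphic. This proves Part 2.
\end{proof}

\subsection{Open sets of metric Lie algebras that flow to nilsolitons}

Regard each real bracket as a metric Lie algebra by using the standard inner product on $\R^n$.

\begin{cor}
For $n\ge279$ there is a nonempty open set $\mathcal U$ of real Lie brackets, invariant under the Lie bracket flow, with the following property. Every trajectory in $\mathcal U$ converges, after rescaling, to a nilsoliton whose Lie algebra is not isomorphic to the initial one.
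\end{cor}

\begin{proof}
Let $\mathcal U$ be the interior of $\mathcal N_n$ in $\mathcal L_n$. It is a union of orbits, so it is invariant under the flow. It does not contain the abelian bracket, which is a degeneration of every bracket. By \cite{lauret11}, the rescaled trajectory of any nonzero nilpotent bracket converges to a nilsoliton.

A nilsoliton has a symmetric positive definite derivation $D$ (\cite{heber}, \cite{lauret01}). Choose a $D$-invariant hyperplane $\fr a$ containing the derived algebra, and a vector $x\notin\fr a$. For $\epsilon\ne0$, the derivation $\ad_x+\epsilon D$ of $\fr a$ has nonzero trace, so the corresponding extension of $\fr a$ is not nilpotent. Hence no nilsoliton lies in $\mathcal U$, and the limit is not isomorphic to the initial algebra.
\end{proof}

\end{document}
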